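\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[a4paper,hmargin=2.8cm,vmargin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
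\newcommand{\cV}{\mathcal{V}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Finite and infinite projections in ample groupoid $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the reduced $C^*$-algebra of a minimal, principal, ample groupoid can be neither stably finite nor purely infinite. Thus the hypothesis on the type semigroup in the dichotomy theorem of B\"onicke--Li and Rainone--Sims cannot be removed. More generally, every countable simple conical refinement monoid other than $0$ and $\N$ is at the same time the type semigroup of such a groupoid and the Murray--von Neumann semigroup of its reduced $C^*$-algebra. This determines exactly which type semigroups force the dichotomy.

The main tool is an isomorphism between the type semigroup of a freely generated ample groupoid and the Murray--von Neumann semigroup of its full $C^*$-algebra.
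\end{abstract}

\maketitle

\section{Introduction}

A simple $C^*$-algebra that absorbs the Jiang--Su algebra is either stably finite or purely infinite \cite{R04}. For simple $C^*$-algebras in general this alternative fails: R{\o}rdam \cite{R03} constructed one that contains both a non-zero finite projection and an infinite projection. His obstruction is an Euler class over an infinite product of spheres. It is therefore natural to ask whether the dichotomy survives for $C^*$-algebras built on a totally disconnected space.

Ample groupoids are the usual setting for this question. Extending work on crossed products in \cite{RS12,Ra17}, B\"onicke and Li \cite[Theorem~D]{BL} and, independently, Rainone and Sims \cite[Theorem~7.4]{RaS} proved the following. If $G$ is a minimal, topologically principal, ample groupoid with compact unit space, and if its type semigroup $S(G)$ is almost unperforated, then $C_r^*(G)$ is stably finite or purely infinite. Kwa\'sniewski, Meyer and Prasad \cite{KMP} weakened the hypothesis on $S(G)$ to having \emph{plain paradoxes}, which means that $(n+1)x\leq nx$ implies $2x\leq x$. For amenable $G$ no hypothesis on $S(G)$ is needed, by recent work of Elek and Tim\'ar \cite{ET} in the principal case and of Liu, Ma and Wu \cite{LMW} in general.

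Two recent constructions point in the opposite direction. Boldrini and Prasad \cite{BP} found minimal, topologically free Cantor actions of $\F_\infty$ whose type semigroups are not almost unperforated. They also show that this defect need not be visible in the reduced crossed product. Keuppens and Mart\'inez \cite{KM} gave a groupoid model for R{\o}rdam's algebra, but its unit space is infinite dimensional. To our knowledge the dichotomy for ample groupoids has remained open. We show that it fails, even for principal groupoids:

\begin{thmx}[see Theorem~\ref{Thm:Counterexample}]\label{ThmA}
For every $n\geq 1$ there is a minimal, principal, ample groupoid $G$ with Cantor unit space such that $M_n(C_r^*(G))$ is finite and $M_{n+1}(C_r^*(G))$ is properly infinite. In particular, the simple $C^*$-algebra $C_r^*(G)$ is neither stably finite nor purely infinite.
\end{thmx}

All groupoids in this paper are Hausdorff and second countable. The type semigroup of a minimal ample groupoid with Cantor unit space is a countable simple conical refinement monoid, and it is not isomorphic to $0$ or $\N$. Our main result says that every such monoid occurs, and that it can be transferred without any loss to the Murray--von Neumann semigroup $V(C_r^*(G))$.

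\begin{thmx}[see Theorem~\ref{Thm:Realization}]\label{ThmB}
Let $M$ be a countable simple conical refinement monoid that is not isomorphic to $\N$, and let $0\neq u\in M$. Then there is a minimal, principal, ample groupoid $G$ with Cantor unit space such that $C^*(G)=C_r^*(G)$ and
$$(M,u)\cong (S(G),[G^{(0)}])\cong (V(C_r^*(G)),[1]),$$
where the second isomorphism is the canonical map.
\end{thmx}

It follows that the hypothesis of \cite{KMP} is the weakest possible one:

\begin{corx}[see Corollary~\ref{Cor:Sharp}]\label{CorC}
For a non-zero countable simple conical refinement monoid $M$ the following are equivalent:
\begin{enumerate}
\item $C_r^*(G)$ is stably finite or purely infinite for every minimal, topologically principal, ample groupoid $G$ with compact unit space and $S(G)\cong M$.
\item $M$ has plain paradoxes.
\end{enumerate}
\end{corx}

Theorem~\ref{ThmB} also produces stably finite examples without strict comparison of projections, as well as minimal non-amenable groupoids whose full and reduced $C^*$-algebras agree. Its proof uses no characteristic classes. Instead it rests on the following result, which confirms a conjecture of Ara and Exel \cite{AE} (see Remark~\ref{Rem:AraExel}).

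\begin{thmx}[see Theorem~\ref{Thm:Free}]\label{ThmD}
Let $H$ be the groupoid freely generated by finitely many homeomorphisms between clopen subsets of a totally disconnected compact metrizable space. Then the canonical map $S(H)\to V(C^*(H))$ is an isomorphism.
\end{thmx}

The purely algebraic counterpart of Theorem~\ref{ThmD}, for separated graphs, is in \cite{AE} and goes back to Bergman \cite{Be}. To handle the $C^*$-completion we express a lower bound for an operator as a sum of squares, as in \cite{HM}, and read this identity as a flow of Hermitian forms on trees. We then shrink the supports of the forms by taking Schur complements, and their indices of inertia record an equidecomposition. Shrinking the radius one step at a time in this way resembles round elimination in distributed computing \cite{Br}.

It remains to pass from full to reduced $C^*$-algebras. In Section~\ref{Sec:Models} we show that the full norm is detected on finite permutation models. This is in the spirit of the theorem of Lubotzky and Shalom on free groups \cite{LS}, which Willett used in his work on weak containment \cite{Wi}. In Section~\ref{Sec:Realization} we plant all these models in one Cantor set carrying an $M$-valued measure. The use of such measures to prescribe type semigroups is due to Dobbertin \cite{Do} and Wehrung \cite{W17}, and Boldrini and Prasad \cite{BP} applied it to minimal actions.

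\section{Preliminaries}
We fix our notation and introduce the groupoids from which the examples are assembled. We put $\N=\{0,1,2,\ldots\}$.

\subsection{Groupoids and their $C^*$-algebras}
Let $G$ be an ample groupoid with compact unit space $X$ and with domain and range maps $d$ and $r$. We refer to \cite[Section~2]{BL} for the basic definitions. We write $\C[G]$ for the $*$-algebra of locally constant, compactly supported functions on $G$. It is spanned by the partial isometries $1_W$, where $W$ is a compact open bisection. Its enveloping $C^*$-algebra is the full $C^*$-algebra $C^*(G)$. The regular representations on the spaces $\ell^2(G_x)$ are jointly faithful on $\C[G]$ and define $C_r^*(G)$.

The algebra $\C[G]$ also acts on $\ell^2(X)$, with $1_W$ sending $\delta_{d(g)}$ to $\delta_{r(g)}$ for $g\in W$ and annihilating the other basis vectors. If $G$ is principal, this representation is the direct sum of one regular representation for each orbit, so it gives the reduced norm.

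A continuous homomorphism $\phi:G\to G'$ that is the identity on the common unit space $X$ maps compact open bisections to compact open bisections. Summation over the fibres of $\phi$ defines a $*$-homomorphism $\phi_*:\C[G]\to\C[G']$ with $\phi_*(1_W)=1_{\phi(W)}$.

\subsection{Monoids and the type semigroup}\label{Sub:Monoids}
Monoids are commutative and carry the algebraic preorder. A monoid $M$ is \emph{conical} if $x+y=0$ implies $x=y=0$. It is \emph{simple} if for all $x$ and all $y\neq0$ there is an $n$ with $x\leq ny$. It is a \emph{refinement monoid} if $\sum_i x_i=\sum_j y_j$ implies that there are $z_{ij}$ with $x_i=\sum_j z_{ij}$ and $y_j=\sum_i z_{ij}$.

Suppose that $M$ has all three properties, and let $y\neq0$. Then every $x$ is a sum of elements below $y$. Consequently, finitely many non-zero elements always have a non-zero lower bound. If $y$ is not a sum of two non-zero elements, it also follows that $M=\N y$. Refining an equation $ny=n'y$ then gives $n=n'$, so that $M\cong\N$.

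The \emph{type semigroup} $S(G)$ is the quotient of $C(X,\N)$ by the congruence generated by $1_{d(W)}\sim 1_{r(W)}$, where $W$ runs through the compact open bisections \cite{BL,RaS}. We write $[a]$ for the class of $a$. For $a\in C(X,\N)$ put
$$p_a=\operatorname{diag}(1_{\{a\geq1\}},1_{\{a\geq2\}},\ldots)\in M_\infty(\C[G]).$$
Then $[a]\mapsto[p_a]$ defines the \emph{canonical map} from $S(G)$ to $V(C^*(G))$, and likewise to $V(C_r^*(G))$.

\subsection{Free groupoids}\label{Sub:Free}
Let $X$ be a totally disconnected compact metrizable space. Let $t=(t_1,\ldots,t_m)$, $m\geq1$, be a tuple of homeomorphisms $t_j:D_j\to R_j$ between clopen subsets of $X$. Let $\F$ be the free group on the symbols $t_j$, and call the elements $t_j^{\pm1}$ \emph{letters}. A reduced word $\gamma\in\F$ defines by composition a homeomorphism $x\mapsto\gamma x$ on a clopen, possibly empty, set $D_\gamma$. The \emph{free groupoid} on $t$ is the ample groupoid
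$$H(t)=\{(\gamma,x)\in\F\times X\mid x\in D_\gamma\},\qquad (\delta,\gamma x)(\gamma,x)=(\delta\gamma,x).$$
A homomorphism from $H(t)$ that is the identity on $X$ can be prescribed freely on the arrows $(t_j,x)$, subject only to respecting domains and ranges.

Let $u_\gamma$ be the characteristic function of $\{\gamma\}\times D_\gamma$, and put $u_j=u_{t_j}$. For clopen sets $A\subseteq X$ we have
\begin{equation}\label{Eq:Relations}
u_j^*u_j=1_{D_j},\qquad u_ju_j^*=1_{R_j},\qquad u_j1_A=1_{t_j(A\cap D_j)}u_j.
\end{equation}
Finitely many applications of these relations turn any polynomial in the elements $1_A,u_j,u_j^*$ into a finite sum $\sum_\gamma f_\gamma u_\gamma^*$, where $f_\gamma$ is locally constant and supported in $D_\gamma$. Such an expression is unique in $\C[H(t)]$. Hence $C^*(H(t))$ is the universal unital $C^*$-algebra generated by $C(X)$ and elements $u_j$ subject to \eqref{Eq:Relations}.

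\section{Projections over free groupoids}\label{Sec:Free}
In this section we fix $H=H(t)$ and prove Theorem~\ref{ThmD}. The main point is that every left invertible matrix over $\C[H]$ can be deformed into one that comes from an equidecomposition.

\subsection*{Hermitian forms}
We identify a Hermitian form $\Theta$ with the real function $\xi\mapsto\Theta(\xi,\xi)$, and we write $n_\pm(\Theta)$ for its indices of inertia. All our forms depend on finitely many coordinates only. Suppose that $\Theta$ is non-degenerate on a finite dimensional subspace $W$. Let $\Theta^W$ be the composition of $\Theta$ with the $\Theta$-orthogonal projection onto $W$. The \emph{Schur complement} $\Theta-\Theta^W$ is invariant under translation by $W$. Splitting the space as $W\oplus W^\perp$ gives the familiar formulas
\begin{equation}\label{Eq:Inertia}
n_\pm(\Theta^W)=n_\pm(\Theta|_W),\qquad n_\pm(\Theta)=n_\pm(\Theta^W)+n_\pm(\Theta-\Theta^W).
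\end{equation}
We say that a linear map $L$ with values in $\C^k$ \emph{dominates} $\Theta$ if $\Theta(\xi)\leq\norm{L\xi}^2$ for all $\xi$.

\begin{lem}\label{Lem:Domination}
Let $\Theta$ be a Hermitian form on a finite dimensional space, and let $\cD$ be the set of linear maps into $\C^k$ that dominate $\Theta$. Then $\cD$ is non-empty if and only if $n_+(\Theta)\leq k$, and in that case it is path connected.
\end{lem}
\begin{proof}
Write $\Theta(\xi)=\norm{P\xi}^2-\norm{N\xi}^2$, where $P\oplus N$ is surjective onto $\C^p\oplus\C^q$ and $p=n_+(\Theta)$. If $p\leq k$, then $P\oplus0\in\cD$. In general, $L\in\cD$ if and only if
\begin{equation}\label{Eq:Contraction}
P=CL+C'N\quad\text{for some contraction }(C\ \ C'):\C^k\oplus\C^q\to\C^p.
\end{equation}
Restricting \eqref{Eq:Contraction} to $\ker N$ shows that $C$ is surjective, so $p\leq k$.

Put $C^+=C^*(CC^*)^{-1}$. The segment from $L$ to $C^+CL=C^+(P-C'N)$ satisfies \eqref{Eq:Contraction}. The path $C^+(P-\tau C'N)$, $\tau\in[0,1]$, satisfies it with $\tau C'$ in place of $C'$. Thus $L$ is joined to $C^+P$ inside $\cD$. Finally, $C^+P$ lies in $\cD$ for every surjective contraction $C:\C^k\to\C^p$, and these contractions form a path connected set.
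\end{proof}

\subsection*{Local families}
For $x\in X$ the fibre $H_x=d^{-1}(x)$ is the vertex set of a tree of degree at most $2m$. For each letter $s$ with $\gamma x\in D_s$ there is an oriented edge from $(\gamma,x)$ to $(s\gamma,x)$. We call this edge \emph{positive} if $s$ is one of $t_1,\ldots,t_m$. Let $\bar e$ denote the opposite of an edge $e$, so that exactly one of $e$ and $\bar e$ is positive. Let $E(v)$ be the set of edges starting at $v$, and let $E^+(v)$ consist of the positive ones. We write $N_\ell(v)$ for the ball of radius $\ell$ around $v$. For an edge $e$ from $v$ to $w$ we put $N_\ell(e)=N_\ell(v)\cup N_\ell(w)$ and $N_{-1}(e)=\emptyset$.

For $a\in C(X,\N)$ and $v\in H$ we abbreviate $a(r(v))$ to $a(v)$. Let $\cV_x(a)$ be the space of finitely supported functions $\xi$ on $H_x$ with $\xi(v)\in\C^{a(v)}$. Right multiplication by an element of $H$ is an isomorphism between two of the trees, and it identifies the corresponding spaces. Consider a family $(\Theta_v)_{v\in H}$ of Hermitian forms on, or linear maps defined on, the spaces $\cV_{d(v)}(a)$. We call it \emph{local} if
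\begin{enumerate}
\item it is invariant under right multiplication,
\item for some $\ell$, each $\Theta_v$ depends only on the coordinates in $N_\ell(v)$, and
\item the matrix of $\Theta_x$ is a locally constant function of the unit $x\in X$.
\end{enumerate}
Local families indexed by oriented edges are defined in the same way. As $X$ is compact, a local family is described by finitely many matrices. Whenever we make a choice at each vertex or edge, it is understood that we make it once for each of the finitely many configurations that occur. The resulting family is then local again.

By an \emph{operator} $T:a\to b$ we mean an element of $p_bM_\infty(\C[H])p_a$. In the regular representations it maps $\cV_x(a)$ to $\cV_x(b)$. The formula $T_v\xi=(T\xi)(v)$ identifies operators with local families of linear maps $T_v:\cV_{d(v)}(a)\to\C^{b(v)}$.

An element $T\in p_bM_\infty(C^*(H))p_a$ is \emph{left invertible} if $T^*T\geq\epsilon p_a$ for some $\epsilon>0$. We then put
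$$\coker T=[p_b-T(T^*T)^{-1}T^*]\in V(C^*(H)).$$
This class is constant along continuous paths of left invertible elements.

\begin{lem}\label{Lem:SameCokernel}
Let $\epsilon>0$, and let $(\Theta_v)$ be a local family of Hermitian forms such that $\sum_{v\in H_x}\Theta_v(\xi)=\epsilon\norm{\xi}^2$ for all $x$ and all $\xi\in\cV_x(a)$. Then all operators $T:a\to b$ such that $T_v$ dominates $\Theta_v$ for every $v$ are left invertible, and they all have the same cokernel.
\end{lem}
\begin{proof}
The forms $\norm{T_v\xi}^2-\Theta_v(\xi)$ are positive semidefinite, so they are equal to $\norm{S_v\xi}^2$ for some operator $S$. Summing over $v$ shows that $T^*T=\epsilon p_a+S^*S$ in every regular representation, and hence in $M_\infty(\C[H])$. Thus $T$ is left invertible. By Lemma~\ref{Lem:Domination}, any two such operators are joined by a continuous path of such operators inside a finite dimensional subspace of $M_\infty(\C[H])$.
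\end{proof}

\begin{defi}
Let $\ell\geq-1$. A \emph{certificate of radius $\ell$} for an operator $T:a\to b$ consists of a number $\epsilon>0$ and a local family $(F_e)$ of Hermitian forms, indexed by the oriented edges, such that:
\begin{enumerate}
\item $F_{\bar e}=-F_e$, and $F_e$ depends only on the coordinates in $N_\ell(e)$;
\item for every $v$, the map $T_v$ dominates the form $Q_v(\xi)=\epsilon\norm{\xi(v)}^2+\sum_{e\in E(v)}F_e(\xi)$.
\end{enumerate}
\end{defi}
Note that $\sum_vQ_v(\xi)=\epsilon\norm{\xi}^2$, so Lemma~\ref{Lem:SameCokernel} applies to the family $(Q_v)$.

\begin{lem}\label{Lem:Certificate}
Every left invertible operator $T:a\to b$ has a certificate.
\end{lem}
\begin{proof}
Choose $n$ with $p_a,p_b\in M_n(\C[H])$, and choose $\epsilon>0$ with $T^*T\geq2\epsilon p_a$. Then $h=T^*T-\epsilon p_a+(1_n-p_a)$ is positive and invertible in $M_n(C^*(H))$.

We recall the standard argument that $h$ lies in the cone $\Sigma$ of finite sums of elements $y^*y$ with $y\in M_n(\C[H])$. This algebra is spanned by partial isometries $w$, and
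$$2+w+w^*=(1+w)^*(1+w)+(1-w^*w)\in\Sigma.$$
Hence $1$ is an algebraic interior point of $\Sigma$ in the self-adjoint part. If $h\notin\Sigma$, the Hahn--Banach theorem gives a state on $M_n(\C[H])$ that is not strictly positive on $h$. Partial isometries act as contractions in its GNS representation, so the state extends to $M_n(C^*(H))$. This is a contradiction.

Compressing by $p_a$ and arranging the elements $yp_a$ in a column, we obtain an operator $S$ with $T^*T=\epsilon p_a+S^*S$. The forms
$$L_v(\xi)=\norm{T_v\xi}^2-\epsilon\norm{\xi(v)}^2-\norm{S_v\xi}^2$$
therefore sum to zero over each tree. Choose $\ell$ such that each $L_v$ depends only on the coordinates in $N_\ell(v)$. Removing an edge $e$ splits the tree into two halves. Let $F_e$ be the sum of the forms $L_y$ over all vertices $y$ in the half that contains the origin of $e$. Then $F_{\bar e}=-F_e$. Hence $F_e$ depends only on coordinates that are within distance $\ell$ of both halves, and these lie in $N_\ell(e)$. On such coordinates only the forms $L_y$ with $y\in N_{2\ell}(e)$ contribute, so the family $(F_e)$ is local. Finally,
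$$\sum_{e\in E(v)}F_e=-\sum_{e\in E(v)}F_{\bar e}=-\sum_{y\neq v}L_y=L_v,$$
and so $Q_v(\xi)=\norm{T_v\xi}^2-\norm{S_v\xi}^2\leq\norm{T_v\xi}^2$.
\end{proof}

The next proposition is the heart of the paper.

\begin{prop}\label{Prop:Reduction}
Suppose that $T:a\to b$ has a certificate of radius $\ell\geq0$. Then there is an operator $T':a\to b'$ with a certificate of radius $\ell-1$ such that $[b']=[b]$ in $S(H)$ and $\coker T'=\coker T$.
\end{prop}
\begin{proof}
Let $(\epsilon,F)$ be the certificate. For an edge $e$ from $v$ to $w$, let $\partial_e$ be the space of vectors supported in $N_\ell(w)\setminus N_\ell(v)$, and put $W_e=W_{\bar e}=\partial_e\oplus\partial_{\bar e}$. Thus $W_e$ consists of the vectors supported in $N_\ell(e)\setminus N_{\ell-1}(e)$.

\emph{Step 1: We may assume that $F_e$ is non-degenerate on $\partial_e$ and on $W_e$.} Put $\alpha=1/(2m)$ and
$$\Delta_e(\xi)=\sum_{y\in N_\ell(e)}\pm\,\alpha^{\operatorname{dist}(y,\{v,w\})}\norm{\xi(y)}^2,$$
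where the sign is positive exactly when $y$ is closer to $v$ than to $w$. Then $\Delta_{\bar e}=-\Delta_e$. In $\sum_{e\in E(v)}\Delta_e$, the coefficient of $\norm{\xi(y)}^2$ is $\deg v$ for $y=v$. It is $(\deg v-1)\alpha^i-\alpha^{i-1}\leq0$ if $y$ has distance $i\in\{1,\ldots,\ell\}$ from $v$, and it is $-\alpha^\ell$ at distance $\ell+1$. So this sum is at most $2m\norm{\xi(v)}^2$. It follows that $(\epsilon-2m\delta,F+\delta\Delta)$ is a certificate for $T$ whenever $0<\delta<\epsilon/(2m)$. The form $\Delta_e$ is non-degenerate on $\partial_e$ and on $W_e$, and only finitely many matrices occur. Hence all but finitely many values of $\delta$ have the required effect.

\emph{Step 2: Schur complements.} Put
$$\Phi_e=F_e^{\partial_e},\qquad\Psi_e=F_e^{W_e}-F_e^{\partial_e},\qquad F'_e=F_e-\Phi_e-\Psi_e=F_e-F_e^{W_e}.$$
Then $F'_{\bar e}=-F'_e$, and $F'_e$ depends only on the coordinates in $N_{\ell-1}(e)$. Moreover $\Phi_e+\Psi_e=-(\Phi_{\bar e}+\Psi_{\bar e})$, that is,
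\begin{equation}\label{Eq:EdgeForm}
\Phi_e+\Phi_{\bar e}=-\Psi_e-\Psi_{\bar e}.
\end{equation}
Let $g_e=n_+(\Phi_e)$ and $k_e=n_-(\Psi_e)$. The form $\Phi_e$ has rank $\dim\partial_e$, and $\Psi_e$ has rank $\dim\partial_{\bar e}$. By \eqref{Eq:Inertia},
$$n_+(F_e^{W_e})=g_e+(\dim\partial_{\bar e}-k_e),\qquad n_-(F_{\bar e}^{W_e})=(\dim\partial_{\bar e}-g_{\bar e})+k_{\bar e}.$$
These two numbers are equal, so
\begin{equation}\label{Eq:Count}
g_e+g_{\bar e}=k_e+k_{\bar e}.
\end{equation}

Now fix a vertex $v$. For $e\in E(v)$, the only summand of $Q_v$ that involves the coordinates of $\partial_e$ is $F_e$. Hence the spaces $\partial_e$, $e\in E(v)$, are mutually orthogonal for $Q_v$, and the orthogonal projection onto $\partial_e$ is the same for $Q_v$ as for $F_e$. So the Schur complement of $Q_v$ with respect to $\bigoplus_{e\in E(v)}\partial_e$ is
$$Q_v^0=Q_v-\sum_{e\in E(v)}\Phi_e.$$
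By \eqref{Eq:Inertia} and Lemma~\ref{Lem:Domination} we have $n_+(Q_v^0)+\sum_{e\in E(v)}g_e=n_+(Q_v)\leq b(v)$. In other words,
$$c(v):=b(v)-\sum_{e\in E(v)}g_e\geq n_+(Q_v^0).$$

\emph{Step 3: The new operator.} By Lemma~\ref{Lem:Domination} there are local families of maps $L_v$, $Y_e$ and $Z_e$, with values in $\C^{c(v)}$, $\C^{g_e}$ and $\C^{k_e}$, that dominate $Q_v^0$, $\Phi_e$ and $-\Psi_e$, respectively. Put $b'(v)=c(v)+\sum_{e\in E(v)}k_e$, and define $T^1:a\to b$ and $T':a\to b'$ by
$$T^1_v=L_v\oplus\bigoplus_{e\in E(v)}Y_e,\qquad T'_v=L_v\oplus\bigoplus_{e\in E(v)}Z_e.$$
Since $T^1_v$ dominates $Q_v$, Lemma~\ref{Lem:SameCokernel} gives $\coker T^1=\coker T$. The map $T'_v$ dominates
$$Q_v^0(\xi)-\sum_{e\in E(v)}\Psi_e(\xi)=\epsilon\norm{\xi(v)}^2+\sum_{e\in E(v)}F'_e(\xi),$$
so $(\epsilon,F')$ is a certificate of radius $\ell-1$ for $T'$.

\emph{Step 4: Comparison of $T^1$ and $T'$.} Using \eqref{Eq:Count}, put
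$$b''(v)=c(v)+\sum_{e\in E^+(v)}(g_e+g_{\bar e})=c(v)+\sum_{e\in E^+(v)}(k_e+k_{\bar e}).$$
As a function on $X$, $b''$ arises from $b$ by replacing, for each $j$, a summand $g\in C(R_j,\N)$ by $g\circ t_j\in C(D_j,\N)$. It arises from $b'$ in the same way. Therefore $[b]=[b'']=[b']$.

For each positive edge $e$, move the direct summand indexed by $\bar e$ to the origin of $e$, and leave all other summands in place. This defines operators $U:b\to b''$ and $U':b'\to b''$ with $U^*U=p_b$, $U'^*U'=p_{b'}$ and $UU^*=U'U'^*=p_{b''}$. We have
$$(UT^1)_v=L_v\oplus\bigoplus_{e\in E^+(v)}(Y_e\oplus Y_{\bar e}),\qquad(U'T')_v=L_v\oplus\bigoplus_{e\in E^+(v)}(Z_e\oplus Z_{\bar e}).$$
By \eqref{Eq:EdgeForm}, both maps dominate $\Theta_v=Q_v^0+\sum_{e\in E^+(v)}(\Phi_e+\Phi_{\bar e})$. As $\sum_v\Theta_v=\sum_vQ_v$, Lemma~\ref{Lem:SameCokernel} applies and gives
$$\coker T^1=\coker UT^1=\coker U'T'=\coker T'.\qedhere$$
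\end{proof}

We also need a fact from $K$-theory, which we deduce from a theorem of Ara and Goodearl.

\begin{lem}\label{Lem:K0}
The group $K_0(C^*(H))$ is generated by the classes $[1_A]$ with $A\subseteq X$ clopen.
\end{lem}
\begin{proof}
Let $\mathcal B$ be a finite Boolean algebra of clopen sets that contains all $D_j$ and $R_j$. Let $\mathcal Y_j$ be the Boolean algebra of all $Y\subseteq D_j$ with $Y\in\mathcal B$ and $t_j(Y)\in\mathcal B$. Let $\mathfrak A$ be the universal unital $C^*$-algebra generated by the $\mathcal B$-measurable functions and elements $u_j$ with $u_j^*u_j=1_{D_j}$ and $u_j1_Yu_j^*=1_{t_j(Y)}$ for $Y\in\mathcal Y_j$. As $\mathcal B$ increases, these algebras have inductive limit $C^*(H)$. So it suffices to prove the assertion for $\mathfrak A$.

Let $P$ run through the atoms of $\mathcal B$, and let $w$ run through the pairs $(j,Y)$ with $Y$ an atom of $\mathcal Y_j$. Let $\mathfrak C$ be the universal $C^*$-algebra generated by mutually orthogonal projections $q_P$ and $q_w$, elements $x_{w,P}$ for $P\subseteq Y$, and elements $y_{w,P}$ for $P\subseteq t_j(Y)$, subject to
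$$x_{w,P}^*x_{w,P}=q_P,\qquad y_{w,P}^*y_{w,P}=q_P,\qquad\sum_Px_{w,P}x_{w,P}^*=q_w=\sum_Py_{w,P}y_{w,P}^*.$$
This is the $C^*$-algebra of a finite separated graph. By \cite[Theorem~5.2]{AG}, the $K_0$-group of such an algebra is generated by the classes of the vertex projections, which here are the $q_P$ and the $q_w$.

Define $\mathfrak A\to\mathfrak C$ by $1_P\mapsto q_P$ and $u_j\mapsto\sum_{w=(j,Y)}\sum_{P,P'}y_{w,P'}^*x_{w,P}$. With matrix units indexed by $0$ and the pairs $w$, define a homomorphism from $\mathfrak C$ to a matrix algebra over $\mathfrak A$ by
$$q_P\mapsto1_P\otimes e_{00},\quad q_w\mapsto1_Y\otimes e_{ww},\quad x_{w,P}\mapsto1_P\otimes e_{w0},\quad y_{w,P}\mapsto u_j^*1_P\otimes e_{w0}.$$
The composition is $z\mapsto z\otimes e_{00}$. Hence $K_0(\mathfrak C)\to K_0(\mathfrak A)$ is surjective, and the lemma follows.
\end{proof}

We can now prove Theorem~\ref{ThmD}.

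\begin{thm}\label{Thm:Free}
For every free groupoid $H=H(t)$, the canonical map $S(H)\to V(C^*(H))$ is an isomorphism.
\end{thm}
\begin{proof}
We first prove the following claim: if $q$ is a projection over $C^*(H)$ with $p_a\oplus q\sim p_b$, then there is $c\in C(X,\N)$ with $[a]+[c]=[b]$ and $q\sim p_c$.

Choose $w\in p_bM_\infty(C^*(H))p_a$ with $w^*w=p_a$ and $p_b-ww^*\sim q$, and choose an operator $T:a\to b$ with $\norm{T-w}<1$. The segment from $w$ to $T$ consists of left invertible elements, so $\coker T=[q]$. Apply Lemma~\ref{Lem:Certificate}, and then apply Proposition~\ref{Prop:Reduction} repeatedly. We obtain $T':a\to b'$ with $[b']=[b]$ and $\coker T'=[q]$ that has a certificate of radius $-1$. This means that $T'_v$ dominates $\epsilon\norm{\xi(v)}^2$ for every $v$. Hence $a\leq b'$ pointwise. By Lemma~\ref{Lem:SameCokernel}, $T'$ has the same cokernel as the operator $\sqrt\epsilon\,p_a:a\to b'$, namely $[p_{b'-a}]$. So $c=b'-a$ proves the claim.

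If $p_a\sim p_b$, the claim with $q=0$ gives $c=0$, and so $[a]=[b]$. Thus the canonical map is injective. If $q$ is any projection over $C^*(H)$, then $[q]=[p_b]-[p_a]$ in $K_0(C^*(H))$ for some $a$ and $b$ by Lemma~\ref{Lem:K0}. Hence $p_{a+n}\oplus q\sim p_{b+n}$ for some $n\in\N$, and the claim gives $q\sim p_c$. Thus the map is surjective.
\end{proof}

\begin{rem}\label{Rem:AraExel}
The tame $C^*$-algebra $\mathcal O(E,C)$ of a finite bipartite separated graph is the full $C^*$-algebra of a free groupoid, and the type semigroup of that groupoid is computed in \cite[Sections~6 and~7]{AE}. Theorem~\ref{Thm:Free} shows that this monoid is $V(\mathcal O(E,C))$, as conjectured in the introduction of \cite{AE}. When $X$ is a point, the theorem says that $V(C^*(\F_m))\cong\N$.
\end{rem}

\section{Finite models}\label{Sec:Models}
Theorem~\ref{Thm:Free} concerns the full norm, whereas we want to control the reduced one. In this section we show that the full norm of a given element is almost attained on $\ell^2(X)$, provided that the generators are changed so as to contain a suitable finite pattern.

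Fix a tuple $t$ and a ball $B\subseteq\F$ around $1$. Let $T=\sum_{\gamma\in B}f_\gamma u_\gamma^*\in\C[H(t)]$, where the $f_\gamma$ are locally constant. If $t'$ is a tuple with the same domains and ranges as $t$, we write $T(t')$ for the operator on $\ell^2(X)$ that is given by the same sum, formed with $t'$.

\begin{prop}\label{Prop:Model}
Let $0\leq\beta<\norm{T}_{C^*(H(t))}$. Let $\cP$ be a clopen partition of $X$ such that every $f_\gamma$ is constant on its atoms and all $D_j$ and $R_j$ are unions of atoms. Then there are a non-empty finite set $\Omega$, a map $\lambda:\Omega\to\cP$ and partial injections $\tau_1,\ldots,\tau_m$ of $\Omega$ with the following properties:
\begin{enumerate}
\item If $\tau_j\omega$ is defined, then $\lambda(\omega)\subseteq D_j$ and $t_j(\lambda(\omega))\cap\lambda(\tau_j\omega)\neq\emptyset$.
\item Let $t'$ have the same domains and ranges as $t$. Suppose that there is an injection $\iota:\Omega\to X$ with $\iota(\omega)\in\lambda(\omega)$ for all $\omega$, and with $t'_j\iota(\omega)=\iota(\tau_j\omega)$ whenever $\tau_j\omega$ is defined. Then $\norm{T(t')}>\beta$.
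\end{enumerate}
\end{prop}
\begin{proof}
Choose a unital representation $\pi$ of $C^*(H(t))$ and a unit vector $\eta$ with $\norm{\pi(T)\eta}>\beta$. We first replace $\eta$ by a scalar function on a measure space, using a Gaussian vector and a scale parameter as in the Maharam extension. Then we discretize.

\emph{Step 1: An invariant measure.} Let $\Pi$ be the spectral measure of $\pi|_{C(X)}$, and put $\eta_\gamma=\pi(u_\gamma^*)\eta$. The measures
$$\rho_{\gamma,\delta}(Y)=\langle\Pi(Y)\eta_\gamma,\eta_\delta\rangle,\qquad\gamma,\delta\in B,$$
form a positive semidefinite matrix for each Borel set $Y$, and $\rho_{\gamma,\gamma}$ is concentrated on $D_\gamma$. For a letter $s$ we have $1_{D_s}u_{\gamma s}^*=u_s^*u_\gamma^*$. Hence $\Pi(Y)\eta_{\gamma s}=\pi(u_s^*)\Pi(sY)\eta_\gamma$ for Borel sets $Y\subseteq D_s$, and therefore
\begin{equation}\label{Eq:Covariance}
\rho_{\gamma s,\delta s}(Y)=\rho_{\gamma,\delta}(sY)\qquad(Y\subseteq D_s).
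\end{equation}

Choose a finite measure $\nu$ on $X$ with respect to which all $\rho_{\gamma,\delta}$ are absolutely continuous. For almost every $x$, let $g=g(x)$ be a centred complex Gaussian vector in $\C^B$ with $\mathbb E\,g_\gamma\overline{g_\delta}=(d\rho_{\gamma,\delta}/d\nu)(x)$. Define a measure $\kappa$ on $X\times(\C^B\setminus\{0\})$ by
$$\int\phi\,d\kappa=\int_X\mathbb E\int_0^\infty\phi(x,cg)\,\frac{dc}{c^3}\,d\nu(x),$$
where $\phi\geq0$ is Borel and $\phi(x,0)=0$. Multiplying the covariance by $h>0$ multiplies the inner expectation by $h$, as the substitution $c\mapsto c\sqrt h$ shows. So $\kappa$ does not depend on $\nu$. Moreover, if $\phi$ involves only some of the coordinates in $\C^B$, then its integral involves only the corresponding submatrix of $\rho$. Put $J_j=\{\gamma\in B\mid\gamma t_j\in B\}$. It now follows from \eqref{Eq:Covariance} that
\begin{equation}\label{Eq:Invariance}
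\int_{x\in D_j}\phi\big(t_jx,(z_{\gamma t_j})_{\gamma\in J_j}\big)\,d\kappa(x,z)=\int_{x\in R_j}\phi\big(x,(z_\gamma)_{\gamma\in J_j}\big)\,d\kappa(x,z)
\end{equation}
for all Borel functions $\phi\geq0$ on $R_j\times\C^{J_j}$ with $\phi(x,0)=0$.

\emph{Step 2: Rounding.} For $N\geq2$ choose a Borel map $q_N:\C\to\C$ with finite range such that $\abs{q_N(z)-z}\leq\abs{z}/N$ if $1/N\leq\abs z\leq N$, and $q_N(z)=0$ otherwise. Fix $g_\gamma\in\C$ and consider the function $c\mapsto q_N(cg_\gamma)/c$ in $L^2\big((0,\infty),\frac{dc}{2c\log N}\big)$. Its norm is at most $2\abs{g_\gamma}$, and its distance from $g_\gamma1_{[1/N,N]}$ tends to $0$ as $N\to\infty$. By dominated convergence,
$$\frac1{2\log N}\int\Big|\sum_\gamma f_\gamma(x)q_N(z_\gamma)\Big|^2d\kappa\ \longrightarrow\ \int_X\mathbb E\Big|\sum_\gamma f_\gamma(x)g_\gamma\Big|^2d\nu=\norm{\pi(T)\eta}^2.$$
In the same way, $(2\log N)^{-1}\int\abs{q_N(z_1)}^2d\kappa\to1$. We can therefore fix $q=q_N$ with
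\begin{equation}\label{Eq:Strict}
\int\Big|\sum_\gamma f_\gamma(x)q(z_\gamma)\Big|^2d\kappa>\beta^2\int\abs{q(z_1)}^2\,d\kappa.
\end{equation}
The set of all $(x,z)$ with $q(z_\gamma)\neq0$ for some $\gamma$ has measure at most $\frac{N^2}2\int_X\mathbb E\max_\gamma\abs{g_\gamma}^2\,d\nu$, which is finite.

\emph{Step 3: The finite set.} Choose a clopen refinement $\cP'$ of $\cP$ such that $sC$ lies in an atom of $\cP$ whenever $s$ is a letter and $C\in\cP'$ is contained in $D_s$. For a non-empty subset $Y$ of an atom of $\cP$, denote that atom by $\langle Y\rangle$. A \emph{type} is a pair $\theta=(C,w)$ with $C\in\cP'$ and $0\neq w\in\C^B$ such that
$$\kappa_\theta=\kappa\{(x,z)\mid x\in C\text{ and }q(z_\gamma)=w_\gamma\text{ for all }\gamma\in B\}$$
is positive. There are finitely many types, and each $\kappa_\theta$ is finite. Put
\begin{align*}
\operatorname{out}_j(\theta)&=\big(\langle C\rangle,\langle t_jC\rangle,(w_{\gamma t_j})_{\gamma\in J_j}\big)&&\text{if }C\subseteq D_j,\\
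\operatorname{in}_j(\theta)&=\big(\langle t_j^{-1}C\rangle,\langle C\rangle,(w_\gamma)_{\gamma\in J_j}\big)&&\text{if }C\subseteq R_j.
\end{align*}
In both cases we leave the value undefined if its third entry is zero. By \eqref{Eq:Invariance} and \eqref{Eq:Strict}, the numbers $n_\theta=\kappa_\theta$ satisfy
\begin{gather}
\sum_{\operatorname{out}_j(\theta)=\zeta}n_\theta=\sum_{\operatorname{in}_j(\theta)=\zeta}n_\theta\qquad\text{for all }j\text{ and }\zeta,\label{Eq:Balance}\\
\sum_{\theta=(C,w)}n_\theta\Big|\sum_\gamma f_\gamma(C)w_\gamma\Big|^2>\beta^2\sum_{\theta=(C,w)}n_\theta\abs{w_1}^2.\label{Eq:Gain}
\end{gather}
The homogeneous linear system \eqref{Eq:Balance} has integer coefficients, so its rational solutions are dense among its real ones. Hence \eqref{Eq:Balance} and \eqref{Eq:Gain} also have a solution in positive integers $n_\theta$.

Let $\Omega$ consist of $n_\theta$ points of each type $\theta$. Write $(C^\omega,w^\omega)$ for the type of $\omega$, and put $\lambda(\omega)=\langle C^\omega\rangle$. For each $\zeta$, use \eqref{Eq:Balance} to choose a bijection from the points with $\operatorname{out}_j=\zeta$ onto the points with $\operatorname{in}_j=\zeta$. Let $\tau_j$ be the union of these bijections. Then (1) holds. Write $\tau_s=\tau_j^{\pm1}$ for the letter $s=t_j^{\pm1}$. By construction, whenever $\gamma$ and $\gamma s$ lie in $B$, we have:
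\begin{equation}\label{Eq:Propagation}
\text{if }\lambda(\omega)\subseteq D_s\text{ and }w^\omega_{\gamma s}\neq0,\text{ then }\tau_s\omega\text{ is defined and }w^{\tau_s\omega}_\gamma=w^\omega_{\gamma s}.
\end{equation}

\emph{Step 4: The vector.} Let $t'$ and $\iota$ be as in (2). Identify $\Omega$ with $\iota(\Omega)$, put $w^x=0$ for $x\in X\setminus\Omega$, and define $\xi\in\ell^2(X)$ by $\xi(x)=w_1^x$. We claim that, for the action given by $t'$,
$$(u_\gamma^*\xi)(x)=w^x_\gamma\qquad(x\in X,\ \gamma\in B).$$
We use induction on the length of $\gamma$. Let $\gamma=\delta s$ be reduced. By the induction hypothesis, the left side is $w_\delta^{sx}$ if $x\in D_s$, and it is $0$ otherwise. If it is non-zero, then $sx\in\Omega$. Now \eqref{Eq:Propagation}, applied to the point $sx$ and the letter $s^{-1}$, gives $x\in\Omega$ and $w_\gamma^x=w_\delta^{sx}$. Suppose instead that $w_\gamma^x\neq0$. Types have positive measure, and $\rho_{\gamma,\gamma}$ is concentrated on a subset of $D_s$, so $\lambda(x)\subseteq D_s$. Then \eqref{Eq:Propagation} gives $w_\delta^{sx}=w_\gamma^x$. This proves the claim.

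The two sides of \eqref{Eq:Gain} are therefore $\norm{T(t')\xi}^2$ and $\beta^2\norm\xi^2$, which proves (2).
\end{proof}

\section{Realizing the type semigroup}\label{Sec:Realization}
Throughout this section, $M$ is a countable simple conical refinement monoid that is not isomorphic to $\N$, and $0\neq u\in M$. By a theorem of Dobbertin \cite{Do} (see also \cite[Chapter~4]{W17}), there are a totally disconnected compact metrizable space $X$ and a map $\mu$ from the clopen subsets of $X$ to $M$ such that:
\begin{enumerate}
\item $\mu$ is additive on disjoint unions, $\mu(X)=u$, and $\mu(A)=0$ if and only if $A=\emptyset$;
\item if $\mu(A)=x+y$, then $A=A'\sqcup A''$ for clopen sets with $\mu(A')=x$ and $\mu(A'')=y$.
\end{enumerate}
By Section~\ref{Sub:Monoids}, $X$ has no isolated points, so it is a Cantor space. For the same reason, finitely many non-empty clopen sets always contain non-empty clopen subsets of one common measure.

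For clopen sets $A$ and $A'$, let $\cI(A,A')$ be the set of $\mu$-preserving homeomorphisms $A\to A'$. The usual back-and-forth argument, based on (2), shows that it is non-empty whenever $\mu(A)=\mu(A')$. We give it the weakest topology in which $h\mapsto h(Y)$ is locally constant for every clopen $Y\subseteq A$. This topology is completely metrizable.

A \emph{space of tuples} is a non-empty finite product $\cU=\prod_j\cI(D_j,R_j)$. Let $\cP$ be a clopen partition of $X$ such that all $D_j$ and $R_j$ are unions of atoms. A \emph{$\cP$-modification} of $t\in\cU$ is a tuple $(h_jt_jh'_j)_j$, where $h_j,h'_j\in\cI(X,X)$ map each atom of $\cP$ to itself. A given neighbourhood of $t$ contains all $\cP$-modifications of $t$ as soon as $\cP$ is fine enough.

The next two lemmas will make our groupoid principal.

\begin{lem}\label{Lem:Avoid}
Let $A\neq\emptyset$ be clopen, and let $f_1,\ldots,f_k$, $k\geq1$, be homeomorphisms between clopen subsets of $X$. Then there is $h\in\cI(A,A)$ such that $h(x)\neq f_i(x)$ whenever both sides are defined.
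\end{lem}
\begin{proof}
Choose disjoint non-empty clopen sets $Z_1,\ldots,Z_{2k}\subseteq A$ of a common measure $z$. The rest of $A$ splits into clopen sets $Z_{2k+1},\ldots,Z_n$ of measure at most $z$. Choose $\mu$-preserving homeomorphisms from each $Z_i$ onto a clopen subset of $Z_1$, and let them be onto $Z_1$ for $i\leq2k$. Together they form a map $A\to Z_1$, each of whose fibres has some finite size $q\geq2k$.

Inside such a fibre, every point has at least $q-k\geq q/2$ permitted images and at least $q/2$ permitted preimages. By Hall's theorem the fibre has a permutation that avoids all the $f_i$. Regard it as a permutation of the indices of the sets $Z_i$ that meet the fibre. The same permutation then works for all nearby fibres. By compactness we can choose the permutations in a locally constant way, and this defines $h$.
\end{proof}

We say that a tuple has \emph{girth greater than $\ell$} if no reduced word $\gamma$ with $1\leq\abs\gamma\leq\ell$ has a fixed point.

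\begin{lem}\label{Lem:Girth}
In a space of tuples $\cU$, the tuples of girth greater than $\ell$ form a dense open set.
\end{lem}
\begin{proof}
By compactness, $t$ has girth greater than $\ell$ if and only if there is a clopen partition $\cP_0$ such that
\begin{equation}\label{Eq:Separation}
\gamma(A\cap D_\gamma)\cap A=\emptyset\qquad(A\in\cP_0,\ 1\leq\abs\gamma\leq\ell).
\end{equation}
For fixed $\cP_0$ this is an open condition.

We prove density by induction on $\ell$, the case $\ell=0$ being trivial. Let $O$ be a neighbourhood of a tuple $t$ of girth greater than $\ell-1$. Choose $\cP_0$ satisfying \eqref{Eq:Separation} for words of length less than $\ell$. Choose a refinement $\cP$ such that all $\cP$-modifications of $t$ lie in $O$ and satisfy the same condition.

For a $\cP$-modification $t'$, consider the graph on $X$ with a $j$-edge from $x$ to $t'_jx$ for each $x\in D_j$. A fixed point of a reduced word of length $\ell$ gives a simple $\ell$-cycle in this graph. Its vertices lie in distinct atoms of $\cP$, because any two of them are joined by a shorter word. So for given $j$ and a given atom $A\subseteq D_j$, the cycle contains at most one $j$-edge that starts in $A$.

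Replace $t'_j$ by $t'_jh$, where $h\in\cI(A,A)$ is extended by the identity. Suppose that an $\ell$-cycle of the new graph contains the $j$-edge starting at $x\in A$. Its other edges are unchanged, so $h(x)=(\gamma t'_j)^{-1}(x)$ for some word $\gamma$ of length $\ell-1$ in the old tuple $t'$. By Lemma~\ref{Lem:Avoid} we can choose $h$ so that this never happens. Starting from $t$, do this once for each pair $(j,A)$. The final tuple has no $\ell$-cycle, since such a cycle would already have been present when the last of its edges was treated.
\end{proof}

A \emph{substitution} is a map $\sigma:\cU'\to\cU$ between spaces of tuples such that each $\sigma(t')_j$ is the disjoint union of a fixed finite list of maps of the form $t'_i$, or of the form $t'_i(t'_k)^{-1}$ where $t'_i$ and $t'_k$ have the same domain. A substitution is continuous. It induces continuous homomorphisms $H(\sigma(t'))\to H(t')$, which are the identity on $X$ and at most double the word length.

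A \emph{polynomial} for $\cU$ is a formal non-commutative polynomial $P$ over $\Q(i)$ in the symbols $u_j$, $u_j^*$ and $1_A$, with $A$ clopen. There are countably many polynomials. Each of them defines an element $P(t)\in\C[H(t)]$ for every $t\in\cU$, and the norm of $P(t)$ is bounded independently of $t$. Replacing $u_j$ by the corresponding sum of terms $u_i$ and $u_iu_k^*$ transports $P$ to a polynomial for $\cU'$. Its value at $t'$ is the image of $P(\sigma(t'))$ in $\C[H(t')]$.

\begin{prop}\label{Prop:Planting}
Let $O\subseteq\cU$ be open, let $P$ be a polynomial, and suppose that $\beta<\norm{P(t)}_{C^*(H(t))}$ for some $t\in O$. Then there are a substitution $\sigma:\cU'\to\cU$ and a non-empty open set $O'\subseteq\sigma^{-1}(O)$ such that $\norm{P(\sigma(t'))}_{\ell^2(X)}>\beta$ for all $t'\in O'$.
\end{prop}
\begin{proof}
We may assume that $\beta\geq0$. Bringing $P(t)$ into the form $T=\sum_{\gamma\in B}f_\gamma u_\gamma^*$ uses only finitely many of the relations \eqref{Eq:Relations}. After shrinking $O$ around $t$, the same formula for $P$ is therefore valid at every tuple in $O$. Choose $\cP$ as in Proposition~\ref{Prop:Model}, and so fine that $O$ contains all $\cP$-modifications of $t$. Let $\Omega$, $\lambda$ and $\tau_j$ be given by that proposition.

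For each $j$, choose distinct points $y_{j,\omega}\in\lambda(\omega)\cap t_j^{-1}(\lambda(\tau_j\omega))$, indexed by the $\omega$ in the domain of $\tau_j$. Then choose distinct points $z_\omega\in\lambda(\omega)$, $\omega\in\Omega$, that differ from all the points $y_{j,\omega'}$ and $t_jy_{j,\omega'}$. This is possible because $X$ has no isolated points. Inside small neighbourhoods of these points we find non-empty clopen sets
$$Y_{j,\omega}\subseteq\lambda(\omega)\cap t_j^{-1}(\lambda(\tau_j\omega)),\qquad Z_\omega\subseteq\lambda(\omega),$$
all of the same measure, with the following property. For each $j$, the sets $Z_\omega$ and $Y_{j,\omega}$ are pairwise disjoint as $\omega$ varies, and so are the sets $Z_\omega$ and $t_j(Y_{j,\omega})$. Fix a clopen set $Z$ of that same measure, and choose $v_\omega\in\cI(Z,Z_\omega)$ and $k_{j,\omega}\in\cI(Z_\omega,Y_{j,\omega})$.

Let $h'_j$ be the involution of $X$ that exchanges $Z_\omega$ with $Y_{j,\omega}$ by means of $k_{j,\omega}$, for all $\omega$ in the domain of $\tau_j$, and fixes all other points. Similarly, let $h_j$ exchange $t_j(Y_{j,\omega})$ with $Z_{\tau_j\omega}$ by means of $v_{\tau_j\omega}v_\omega^{-1}k_{j,\omega}^{-1}t_j^{-1}$. Both maps preserve the atoms of $\cP$. So $\tilde t=(h_jt_jh'_j)_j$ lies in $O$, and $\tilde t_j=v_{\tau_j\omega}v_\omega^{-1}$ on $Z_\omega$ whenever $\tau_j\omega$ is defined.

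Remove from $D_j$ the sets $Z_\omega$ with $\omega$ in the domain of $\tau_j$, and remove from $R_j$ those with $\omega$ in its range. Call the results $D'_j$ and $R'_j$. Put
$$\cU'=\prod_j\cI(D'_j,R'_j)\times\prod_{\omega\in\Omega}\cI(Z,Z_\omega),\qquad\sigma\big((t'_i),(v'_\omega)\big)_j=t'_j\sqcup\bigsqcup_\omega v'_{\tau_j\omega}(v'_\omega)^{-1}.$$
The open set $O'=\sigma^{-1}(O)$ is non-empty, since $\tilde t$ is in the image of $\sigma$. For any element of $O'$ and any $x\in Z$, the map $\iota(\omega)=v'_\omega(x)$ satisfies the hypothesis of Proposition~\ref{Prop:Model}(2). This gives the desired inequality.
\end{proof}

We are ready to prove Theorem~\ref{ThmB}.

\begin{thm}\label{Thm:Realization}
There is a minimal, principal, ample groupoid $G$ with unit space $X$ such that:
\begin{enumerate}
\item $C^*(G)=C_r^*(G)$;
\item $\mu$ induces an isomorphism $S(G)\to M$, which sends $[1_X]$ to $u$;
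\item the canonical map $S(G)\to V(C_r^*(G))$ is an isomorphism.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{The construction.} Let $(A_n,A'_n)_{n\in\N}$ list all pairs of clopen sets of equal measure. Let $(k_n,i_n)_{n\in\N}$ list $\N\times\N$ in such a way that $k_n\leq n$ and each pair occurs infinitely often. We define spaces of tuples $\cU_n$, non-empty open sets $O_n\subseteq\cU_n$ and substitutions $\sigma_n:\cU_{n+1}\to\cU_n$, starting from $\cU_0=O_0=\cI(X,X)$. As soon as $\cU_k$ is defined, we fix a complete metric on it and a list $(P_{k,i})_{i\in\N}$ of its polynomials.

Suppose that $\cU_n$ and $O_n$ are given. Let $P_n$ be the polynomial $P_{k_n,i_n}$, transported to $\cU_n$, and put
$$\beta_n=\sup_{t\in O_n}\norm{P_n(t)}_{C^*(H(t))}.$$
Proposition~\ref{Prop:Planting}, applied with $\beta=\beta_n-2^{-n}$, gives $\sigma:\cU'\to\cU_n$ and $O'$. Put $\cU_{n+1}=\cU'\times\cI(A_n,A'_n)$, and let $\sigma_n$ be the projection onto $\cU'$ followed by $\sigma$. By Lemma~\ref{Lem:Girth} there is a non-empty open set $O_{n+1}$ such that
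\begin{itemize}
\item its closure is contained in $O'\times\cI(A_n,A'_n)$,
\item its elements have girth greater than $(n+1)2^{n+1}$, and
\item its image in $\cU_k$ has diameter at most $2^{-n}$ for every $k\leq n+1$.
\end{itemize}
For each $k$, the closures of the images of the sets $O_n$ in $\cU_k$ decrease to a single tuple $t^k$. By continuity $\sigma_k(t^{k+1})=t^k$, and $t^k\in\sigma_k(\overline{O_{k+1}})\subseteq O_k$. Put $H_n=H(t^n)$. The substitutions give homomorphisms $\phi_{n,k}:H_k\to H_n$ for $k\leq n$.

\emph{The groupoid.} An element of $H_k$ of word length at most $\ell$ is mapped to an element of $H_n$ of word length at most $\ell2^n$, and $t^n$ has girth greater than $n2^n$. This has the following consequence.
\begin{itemize}
\item[$(*)$] Let $h,h'\in H_k$ have word length at most $\ell$, and let $n\geq\max(k,2\ell)$. Then $\phi_{n,k}(h)=\phi_{n,k}(h')$ if and only if $d(h)=d(h')$ and $r(h)=r(h')$.
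\end{itemize}
Let $\psi_n=(r,d):H_n\to X\times X$, and let $G$ be the increasing union of the equivalence relations $\psi_n(H_n)$. By $(*)$, the set on which two words in $t^k$ agree is clopen. Hence the graphs of the restrictions of words to clopen sets form a countable basis for a topology on $G$. In this topology $G$ is a principal ample groupoid, and the $\psi_n$ are continuous homomorphisms. It is Hausdorff because the inclusion $G\to X\times X$ is continuous.

Every element of $\C[G]$ lies in the image of some $(\psi_n)_*$. If $f\in\C[H_k]$ and $(\psi_k)_*f=0$, then $(*)$ shows that $(\phi_{n,k})_*f=0$ for large $n$. So $\C[G]=\varinjlim\C[H_n]$. By the universal property of enveloping $C^*$-algebras,
\begin{equation}\label{Eq:Limit}
C^*(G)=\varinjlim C^*(H_n).
\end{equation}

\emph{Proof of} (1). Let $f\in\C[G]$ be the image of $P_{k,i}(t^k)$. For each of the infinitely many $n$ with $(k_n,i_n)=(k,i)$, it is also the image of $P_n(t^n)$. Hence
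$$\norm f_{C^*(G)}\leq\norm{P_n(t^n)}_{C^*(H_n)}\leq\beta_n<\norm{P_n(t^n)}_{\ell^2(X)}+2^{-n}=\norm f_{C_r^*(G)}+2^{-n}.$$
The strict inequality holds because $t^n=\sigma_n(t^{n+1})$ with $t^{n+1}\in O_{n+1}$. The last equality holds because $G$ is principal. Such elements $f$ are dense in $C^*(G)$, so (1) follows.

\emph{Proof of} (2). All compact open bisections of $G$ preserve $\mu$. So $\sum_i[1_{B_i}]\mapsto\sum_i\mu(B_i)$ is a well-defined homomorphism $S(G)\to M$. It is surjective, since every element of $M$ is a sum of elements below $u$, and each of these is a value of $\mu$. Suppose that $\sum_i\mu(B_i)=\sum_j\mu(C_j)$. Refinement gives clopen partitions $B_i=\bigsqcup_jB_{ij}$ and $C_j=\bigsqcup_iC_{ij}$ with $\mu(B_{ij})=\mu(C_{ij})$. Each pair $(B_{ij},C_{ij})$ is the domain and range of a generator of some $H_n$. Hence $\sum_i[1_{B_i}]=\sum_j[1_{C_j}]$, and the homomorphism is injective.

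In particular, $[1_X]$ is below a multiple of $[1_A]$ for every non-empty clopen set $A$. So every orbit meets $A$, and $G$ is minimal.

\emph{Proof of} (3). The functor $V$ commutes with the inductive limit \eqref{Eq:Limit}. By Theorem~\ref{Thm:Free}, every class in $V(C^*(G))$ is therefore of the form $[p_a]$. If $p_a\sim p_b$ over $C^*(G)$, then the same is true over some $C^*(H_n)$. By Theorem~\ref{Thm:Free} again, $[a]=[b]$ in $S(H_n)$, and hence in $S(G)$. Together with (1), this proves (3).
\end{proof}

\section{The dichotomy}
To apply Theorem~\ref{Thm:Realization} we need suitable monoids. By Wehrung's embedding theorem \cite[Corollary~2.7]{W98}, every simple conical monoid $M_0$ is a submonoid of a simple conical refinement monoid $M$ such that
\begin{equation}\label{Eq:Unitary}
x\in M_0\ \text{ and }\ x+z\in M_0\quad\Longrightarrow\quad z\in M_0.
\end{equation}
If $M_0$ is countable, we can take $M$ to be countable. Indeed, it suffices to close $M_0$ under addition and under chosen witnesses for refinement and for simplicity.

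\begin{thm}\label{Thm:Counterexample}
For every $n\geq1$ there is a minimal, principal, ample groupoid $G$ with Cantor unit space such that $M_n(C_r^*(G))$ is finite and $M_{n+1}(C_r^*(G))$ is properly infinite. The $C^*$-algebra $C_r^*(G)$ is simple, and it is neither stably finite nor purely infinite.
\end{thm}
\begin{proof}
Let $M_0=\{0,1,\ldots,n,\infty\}$, where every sum exceeding $n$ is $\infty$. Choose a countable $M$ as above, and let $u=1$. By \eqref{Eq:Unitary}, the equation $nu+z=nu$ forces $z=0$. On the other hand $2(n+1)u=(n+1)u$, and in particular $M\not\cong\N$. Theorem~\ref{Thm:Realization} gives a groupoid $G$ with $(V(C_r^*(G)),[1])\cong(M,u)$, so $1_n$ is finite and $1_{n+1}$ is properly infinite. Since $G$ is minimal and principal, $C_r^*(G)$ is simple \cite[Section~3]{BL}.
\end{proof}

\begin{cor}\label{Cor:Sharp}
For a non-zero countable simple conical refinement monoid $M$ the following are equivalent:
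\begin{enumerate}
\item $C_r^*(G)$ is stably finite or purely infinite for every minimal, topologically principal, ample groupoid $G$ with compact unit space and $S(G)\cong M$.
\item $M$ has plain paradoxes.
\end{enumerate}
\end{cor}
\begin{proof}
$(1)\Rightarrow(2)$: Suppose that $x\neq0$ and $(n+1)x\leq nx$. Then $M\not\cong\N$, so we can apply Theorem~\ref{Thm:Realization} with $u=x$. The resulting algebra $C_r^*(G)$ is not stably finite. By (1) it is purely infinite, so its unit is properly infinite. This means that $2x\leq x$.

$(2)\Rightarrow(1)$: This is contained in \cite[Theorem~B]{KMP}, and we recall the short argument. If no non-zero $x$ satisfies $(n+1)x\leq nx$ for any $n$, then $C_r^*(G)$ is stably finite by \cite[Theorem~E]{BL}. Otherwise $2x\leq x$ for some $x\neq0$, and by simplicity every element lies below $x$. Given $y\neq0$, choose $k$ with $x\leq ky$. Then $(k+1)y\leq x\leq ky$, and hence $2y\leq y$. So $C_r^*(G)$ is purely infinite by \cite[Corollary~C]{BL}.
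\end{proof}

Comparison can also fail on the stably finite side.

\begin{cor}\label{Cor:Perforation}
There is a minimal, principal, ample groupoid $G$ with Cantor unit space such that $C_r^*(G)$ is stably finite and $V(C_r^*(G))$ is not almost unperforated.
\end{cor}
\begin{proof}
Let $M_0=\{0,2,3,4,\ldots\}\subseteq\N$, choose a countable $M$ as above, and put $x=2$ and $u=3$. Then $3x=2u$, while $x\not\leq u$ in $M$ by \eqref{Eq:Unitary}. In particular $M\not\cong\N$. Again by \eqref{Eq:Unitary}, the equation $nu+z=nu$ forces $z=0$. Now apply Theorem~\ref{Thm:Realization}.
\end{proof}

\begin{rem}
The type semigroup of a minimal amenable ample groupoid with compact unit space is almost unperforated \cite[Theorem~B]{LMW}. So the groupoids in Theorem~\ref{Thm:Counterexample} and Corollary~\ref{Cor:Perforation} are not amenable, although their full and reduced $C^*$-algebras coincide. Being minimal, they are inner exact. Hence inner exactness and weak containment together do not imply amenability; see \cite{AD} for this problem. The earlier non-amenable groupoids with weak containment in \cite{Wi,AF} are not minimal.
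\end{rem}

Two neighbouring questions are not settled here. First, our groupoids are not obtained as transformation groupoids, because the relations planted in Proposition~\ref{Prop:Planting} hold only on small clopen sets. We do not know whether the dichotomy holds for all reduced crossed products by minimal, topologically free group actions on the Cantor space. Secondly, the Murray--von Neumann semigroups of our algebras have refinement, but we do not claim that the algebras have real rank zero. The dichotomy and realization problems for $C^*$-algebras of real rank zero, discussed in \cite{ABCPV}, are therefore left open.

\end{document}
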